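\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Thickness, sparse covers and volume bounds]{Thickness, Sparse Covers\\ and Optimal Volume Bounds on Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The topology of a closed Riemannian $n$-manifold $M$ is estimated by the ratio $V$ of its volume to the $n$-th power of its injectivity radius, with no assumption on curvature. We prove that $M$ is homotopy dominated by a complex with at most $C_nV\log^n(2+V)$ simplices, and that the same holds for thick submanifolds. In Gromov's 1983 estimate of the simplicial height of a homology class by its systolic volume $\sigma$, we replace the factor $\exp(C\sqrt{\log\sigma})$ with the optimal factor $\log^n\sigma$. The same method bounds the $L^2$-Betti numbers and the Euler characteristic of an aspherical manifold by its minimal volume entropy. We also estimate the number of homotopy types, and in dimension three the number of diffeomorphism types.
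\end{abstract}
\maketitle

\section{Introduction}

Let $M^n$, $n\geq2$, be a complete connected Riemannian manifold with volume $v(M)$ and injectivity radius $i(M)$. The thickness $i(K,M)$ of a compact $C^{1,1}$ submanifold $K$ is the injectivity radius of its normal exponential map. Lower bounds on these radii and an upper bound on volume restrict the topology, whatever the curvature may be. We determine the order of growth of this restriction. We write $L(V)=\log(2+V)$, and $C_n,c_n$ denote positive constants which depend only on $n$ and may change from line to line.

The problem comes from two directions, the isoembolic inequality and the systolic inequality. Let $V=v(M)/i(M)^n$. By Croke's estimate [Cr], $M$ is covered by $C_nV$ small balls. Yamaguchi [Y] and Durumeric [D1] obtained bounds in terms of $V$ for the number of homotopy types and for the Betti numbers. The difficulty in making such bounds efficient is that the balls may overlap very much, so that their nerve has far more than $V$ simplices.

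Gromov met this difficulty in systolic geometry [Gr2, 6.4]. For a homology class $a$ of a group, with systolic volume $\sigma$, he proved that
\[
\|a\|\leq C_n\,\sigma L(\sigma)^n\qquad\text{and}\qquad
\mathrm{height}(a)\leq C_n\,\sigma\exp\big(C_n\sqrt{L(\sigma)}\big).
\]
Here $\|a\|$ is the real simplicial volume, and the simplicial height is the number of simplices needed to carry $a$. The first estimate is optimal, but it is the second which controls Betti numbers and torsion. The problem left by these estimates is whether the second also holds with $L(\sigma)^n$. The factor $\exp(C\sqrt{\log})$ appears again in the later work on torsion [BB], on the simplicial complexity of groups [BBB] and on the injectivity radius [Ch], and to our knowledge it has not been improved. We solve this problem. The formal definitions are in Section 2.

\begin{theorem}
Let $K$ be a compact connected $C^{1,1}$ submanifold $(\partial K=\emptyset)$ of a complete connected Riemannian manifold $M^n$, where $K=M$ is allowed. Let $0<\varepsilon\leq\min\{i(K,M),i(M)\}$ be finite, and let $V=v(B(K,\varepsilon))/\varepsilon^n$. Then $K$ is homotopy dominated by a simplicial complex $Y$ with $\dim Y\leq n$ and with at most
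\[
C_nV\log^n(2+V)
\]
simplices. If $K=M$, one can also require that $\pi_1(Y)\cong\pi_1(M)$.
\end{theorem}

\begin{theorem}
Let $G$ be a finitely presented group.

i. For $n\geq2$ and $0\neq a\in H_n(G;\mathbf Z)$, the height and the systolic volume satisfy
\[
h(a)\leq C_n\,\sigma(a)\log^n(2+\sigma(a)).
\]

ii. If $G$ is nontrivial and has no free factor $\mathbf Z$, then its simplicial complexity and its systolic area satisfy
\[
\kappa(G)\leq C\,\sigma(G)\log^2(2+\sigma(G)).
\]
\end{theorem}

\begin{corollary}
Let $M^n$ be closed and $V=v(M)/i(M)^n$. For every field $\mathbf F$,
\[
\sum_kb_k(M;\mathbf F)+\sum_k\log|\mathrm{Tors}\,H_k(M;\mathbf Z)|\leq C_nV\log^n(2+V).
\]
If $M$ is orientable and aspherical, this also holds with $V=v(M)/\mathrm{sys}(M)^n$.
\end{corollary}

The factor $\log^n$ is optimal in Theorem 2 in every dimension, and in Theorem 1 and Corollary 1 in every even dimension. In odd dimensions we only show that the best exponent in Corollary 1 lies between $n-1$ and $n$.

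On the universal cover, the logarithm is replaced by the volume entropy. Gromov [Gr1] proved that $\|M\|\leq C_n\omega(M)^n$, where $\omega(M)$ is the minimal volume entropy. He asked whether the $L^2$-Betti numbers of an aspherical manifold vanish when $\|M\|=0$ [Gr3, 8.A]. Sauer [Sa] bounded them by the minimal volume. Braun and Sauer [BrS], extending Guth's method [Gu], bounded them by the volume, given an upper bound for the volumes of the unit balls in the universal cover. We do not answer Gromov's question, but we prove its analogue for the entropy, which to our knowledge was also open.

\begin{theorem}
For every closed aspherical smooth manifold $M^n$,
\[
|\chi(M)|\leq\sum_kb_k^{(2)}(M)\leq C_n\,\omega(M)^n.
\]
In particular, $\omega(M)=0$ implies $\chi(M)=0$.
\end{theorem}

The setting of Theorem 1 is that of Durumeric's treatment of thick submanifolds [D2]. There the thickness is described by metric balls which touch $K$ without entering it. The type of $K$ is recorded by its incidences with a finite family of balls, whose number is bounded by Croke's estimate, and it is recovered from this record along short geodesics. The constants depend on the curvature of $M$. We also use a finite family of balls, but our record is sparse. We give random radii to the balls of the family, and we record only which of them can be touched at nearly the same time by a ball growing from a point. The expected number of such balls is bounded independently of the geometry.

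Exponentially distributed radii were introduced for graph algorithms by Miller, Peng and Xu [MPX], and Lemma 1 below is due to them and Vladu [MPVX]. Random Voronoi tessellations were used for the cost of groups in [FMW]. Nerves are used as in [Gr2] and [BBB], and counting only the simplices whose vertices have distinct labels is a familiar device for simplicial volume, see [Gr1] and [A].

Section 3 contains the construction of the covers and the proof of Theorem 1. Theorems 2 and 3 are proved in Section 4. In the last section we show that the bounds are optimal, and we estimate the number of topological types. In particular, we prove that a closed orientable $3$-manifold has a triangulation with at most $CV\log^3(2+V)$ tetrahedra, where $V=v(M)/i(M)^3$.

\section{Basic Definitions}

\begin{definition}
i. In a metric space, $B(A,r)=\{x:d(x,A)<r\}$. A $\rho$-net is a maximal set of points with mutual distances at least $\rho$.

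ii. $i(M)$ is the infimum of the pointwise injectivity radii. $i(K,M)$ is the supremum of all $r$ such that the normal exponential map of $K$ is one-to-one on the vectors of length less than $r$. We set $i(M,M)=\infty$.
\end{definition}

\begin{definition}
i. A Riemannian polyhedron is a finite connected simplicial complex with a smooth Riemannian metric on each simplex, agreeing on common faces. It carries the length metric, and $v$ denotes the volume in the top dimension.

ii. The nerve of a cover $\{U_p\}$ has a simplex for each finite set of indices whose sets have a common point.

iii. $Y$ homotopy dominates $K$ if there are maps $K\to Y\to K$ whose composition is homotopic to the identity.
\end{definition}

\begin{definition}
Let $BG$ be a $K(G,1)$ complex and $a\in H_n(G;\mathbf Z)$.

i. A geometric cycle for $a$ is a Riemannian polyhedron $X$ which is a closed oriented $n$-pseudomanifold, with a map $f:X\to BG$ such that $f_*[X]=a$. Its systole $\mathrm{sys}(X)$ is the least length of a loop whose image under $f$ is not contractible. The systolic volume is $\sigma(a)=\inf v(X)/\mathrm{sys}(X)^n$.

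ii. The height $h(a)$ is the least integer $h$ with the following property. There are a simplicial complex $Y$ with at most $h$ simplices, a map $F:Y\to BG$, and an integral simplicial cycle $z=\sum a_js_j$ in $Y$, such that $F_*[z]=a$ and $\sum|a_j|\leq h$.

iii. $\sigma(G)$ is the infimum of $v(X)/\mathrm{sys}(X)^2$ over the $2$-dimensional Riemannian polyhedra with $\pi_1(X)\cong G$, where $\mathrm{sys}$ is the least length of a noncontractible loop. $\kappa(G)$ is the least number of triangles in a finite $2$-complex with fundamental group $G$.
\end{definition}

Because of the condition on the coefficients, $h(a)$ bounds both Gromov's simplicial height and $\|a\|$.

\begin{definition}
For a closed manifold $(M^n,g)$ with universal cover $\widetilde M$, let
\[
\mathrm{ent}(g)=\lim_{r\to\infty}\frac1r\log v(B(x,r;\widetilde M)),\qquad
\omega(M)=\inf_g\ \mathrm{ent}(g)\,v(M,g)^{1/n}.
\]
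\end{definition}

\begin{definition}
Let $P$ be a finite subset of a metric space $X$, with weights $t_p\geq0$, $p\in P$.

i. Define
\[
u_p(x)=t_p-d(x,p),\qquad \Phi=\max_pu_p,\qquad
m(x,\delta)=\#\{p:u_p(x)\geq\Phi(x)-\delta\}.
\]

ii. The label $\ell(x)$ is a point $p$ with $u_p(x)=\Phi(x)$. A simplex of a triangulation of $X$ is rainbow if its vertices have distinct labels.
\end{definition}

In a geodesic space, $-\Phi(x)$, when positive, is the radius of the largest open ball about $x$ which avoids all of the closed balls of radius $t_p$ about the points $p$. Then $m(x,\delta)$ counts those which are reached when this radius grows by $\delta$. Since $u_p$ and $\Phi$ are $1$-Lipschitz,
\begin{equation}\label{lip}
\Phi(y)-u_p(y)\leq\Phi(x)-u_p(x)+2d(x,y).
\end{equation}

\section{Sparse Covers}

Throughout this section, random weights of mean $\rho$ are independent random variables with $\mathbf P(t_p>s)=e^{-s/\rho}$ for $s\geq0$.

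\begin{lemma}
For random weights of mean $\rho$, every $x\in X$, $\delta>0$ and $k\geq0$,
\[
\mathbf P\big(m(x,\delta)\geq k+1\big)\leq(1-e^{-\delta/\rho})^k\leq(\delta/\rho)^k.
\]
\end{lemma}

\begin{proof}
We may assume $1\leq k<\#P$. Almost surely the numbers $u_p(x)$ are distinct. For $S\subset P$ with $\#S=k$, let $A_S$ be the event that the $k$ largest of them have their indices in $S$. Condition on the weights $t_q$, $q\notin S$, and let $y=\max_{q\notin S}u_q(x)$. Then $A_S$ says that $u_p(x)>y$ for all $p\in S$. On $A_S$, we have $m(x,\delta)\geq k+1$ if and only if $u_p(x)\leq y+\delta$ for all $p\in S$. For every real $b$,
\[
\mathbf P(t_p\leq b+\delta\mid t_p>b)\leq1-e^{-\delta/\rho}.
\]
By independence, $\mathbf P(A_S\text{ and }m(x,\delta)\geq k+1)\leq(1-e^{-\delta/\rho})^k\,\mathbf P(A_S)$. Now add over $S$.
\end{proof}

If an $n$-simplex of diameter at most $\delta$ is rainbow, then $m(x,2\delta)\geq n+1$ at its first vertex $x$, by (\ref{lip}). Hence for each such simplex $s$,
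\begin{equation}\label{rain}
\mathbf P(s\text{ is rainbow})\leq(2\delta/\rho)^n.
\end{equation}

\begin{lemma}
Let $X$ be an $n$-dimensional Riemannian polyhedron. For all sufficiently small $\delta$, it has a subdivision with at most $C_nv(X)\delta^{-n}$ simplices of dimension $n$, in which all diameters of simplices and lengths of edges are at most $\delta$.
\end{lemma}

\begin{proof}
After a first subdivision, lengths in each maximal simplex are within a factor $2$ of those for a constant metric. Cut each maximal simplex by a grid of cubes of diameter $\delta/2$ for its constant metric. Cut each of the other simplices by the grids of all the maximal simplices which contain it. This decomposes $X$ into convex cells, and the boundary of each cell is a union of cells. Cone each cell from an interior point, in the order of increasing dimension.

At most $C_nv(X)\delta^{-n}$ of the $n$-cells are cubes disjoint from the old $(n-1)$-skeleton, and each of these gives $2^nn!$ simplices. There are $O(\delta^{1-n})$ other $n$-cells, and each gives $O(1)$ simplices, with constants depending on $X$ but not on $\delta$. Their contribution is negligible for small $\delta$.
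\end{proof}

\begin{proposition}
Let $X$ be a compact metric space with a $\rho$-net $P$ of $N$ points. Let $\tau$ be a triangulation of $X$ with $T$ simplices of dimension $n$, all of whose simplices have diameter at most $\delta<\rho/2$. Then there are weights for which the open cover
\[
U_p=\{x\in X:u_p(x)>\Phi(x)-\rho\},\qquad p\in P,
\]
and its nerve $\mathcal N$ satisfy the following.

i. $U_p\subset B(p,R)$, where $R=\rho(\log(4N)+2)$.

ii. $\mathcal N$ has at most $4\cdot41^{k+1}N$ simplices of dimension $k$, for every $k$.

iii. At most $4T(2\delta/\rho)^n$ of the $n$-simplices of $\tau$ are rainbow.

iv. The labels define a simplicial map $\varphi:\tau\to\mathcal N$. For each $x$, $\varphi(x)$ lies in a simplex all of whose vertices $p$ satisfy $x\in U_p$.

v. If $X$ is a geodesic space, then each $U_p$ is path connected.
\end{proposition}

\begin{proof}
Choose random weights of mean $\rho$. We show that each of (i)--(iii) fails with probability at most $1/4$, and that (iv) and (v) always hold.

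i. With probability at least $3/4$, all $t_p\leq\rho\log(4N)$. We have $\Phi\geq-\rho$, since $P$ is a net. Thus $x\in U_p$ implies $d(x,p)<t_p+2\rho\leq R$.

ii. Let $f_k$ be the number of $k$-simplices. Suppose $x\in U_{p_0}\cap\dots\cap U_{p_k}$, and choose $z\in P$ with $d(x,z)<\rho$. By (\ref{lip}), all $p_j$ are counted in $m(z,3\rho)$. Hence
\[
f_k\leq\sum_{z\in P}\binom{m(z,3\rho)}{k+1}.
\]
Let $q=1-e^{-3}$. By $\binom m{k+1}=\sum_{j<m}\binom jk$ and Lemma 1,
\[
\mathbf Ef_k\leq N\sum_{j\geq k}\binom jkq^j=\frac{Nq^k}{(1-q)^{k+1}}\leq Ne^{3(k+1)}.
\]
Since $e^3/41<1/2$, the expectation of $\sum_k41^{-(k+1)}f_k$ is at most $N$. By Markov's inequality, this sum is at most $4N$ with probability at least $3/4$.

iii. This follows from (\ref{rain}) and Markov's inequality.

iv. If $w$ is a vertex of a simplex $s$, then $s\subset U_{\ell(w)}$, by (\ref{lip}) and $2\delta<\rho$.

v. Move a point $x\in U_p$ toward $p$ along a minimal geodesic. Then $u_p$ increases at unit rate and $\Phi$ increases at most at unit rate. Hence the geodesic stays in $U_p$.
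\end{proof}

The scale $\rho$ will always be chosen as follows. Let $A>0$ and $0<\eta<1$ be given. We have $\log(4A)\leq2L(A)$, and $\rho\log(1/\rho)\to0$ as $\rho\to0$. Hence there is $c=c(n,\eta)>0$ such that $\rho=c/L(A)$ satisfies $\rho\leq\eta$ and
\begin{equation}\label{scale}
N\leq A\rho^{-n}\quad\Longrightarrow\quad R\leq\eta\ \text{ and }\ N\leq c^{-n}AL(A)^n.
\end{equation}

\begin{lemma}
Let $i(M)\geq1$, and let $Y$ be a finite simplicial complex with ordered vertices and $\dim Y\leq n$. Let $\psi$ map the vertices of $Y$ to $M$, sending adjacent vertices to points at distance at most $s<1/n$. Then $\psi$ extends continuously to $Y$ so that the image of each simplex is within distance $ns$ of the image of its first vertex.
\end{lemma}

\begin{proof}
Define $\psi$ on $[p_0,\dots,p_k]$ as the geodesic cone from $\psi(p_0)$ over $\psi([p_1,\dots,p_k])$. By induction, the latter set is within $s+(k-1)s<1$ of $\psi(p_0)$. So the minimal geodesics are unique and vary continuously. The definitions agree on common faces.
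\end{proof}

\begin{lemma}
In Proposition 1, let $X$ be a Riemannian polyhedron, let $\tau$ be given by Lemma 2, and let $R\leq\eta$.

i. $\varphi_*:\pi_1(X)\to\pi_1(\mathcal N)$ is onto.

ii. If $f:X\to BG$ takes every loop of length at most $6\eta$ to a contractible loop, then $f$ is homotopic to $F\circ\varphi$ for some $F:\mathcal N\to BG$.
\end{lemma}

\begin{proof}
i. By Proposition 1(iv), $\varphi(U_p)$ lies in the closed star of $p$, which is contractible. Let the base point $x_0$ be a vertex of $\tau$, and let $p_0,\dots,p_l=p_0$ be an edge loop at $p_0=\ell(x_0)$. Choose $x_j\in U_{p_{j-1}}\cap U_{p_j}$ for $1\leq j\leq l$, and set $x_{l+1}=x_0$. Join $x_j$ to $x_{j+1}$ within $U_{p_j}$. Each $\varphi(x_j)$, $1\leq j\leq l$, lies in a simplex which contains $p_{j-1}$ and $p_j$. Hence, working in one star at a time, the image of this loop is homotopic to the edge loop relative to the base point.

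ii. Set $F(p)=f(p)$ at the vertices. Map each edge $pq$ to the image under $f$ of a minimal geodesic from $p$ to $q$, whose length is less than $2\eta$. By the hypothesis $F$ extends over the triangles, and by asphericity it extends over $\mathcal N$.

Join each vertex $w$ of $\tau$ to $\ell(w)$ by a minimal geodesic, of length less than $\eta$. This defines a homotopy from $f$ to $F\circ\varphi$ on the vertices. For an edge $ww'$, the loop through $w,\ell(w),\ell(w'),w'$ has length less than $4\eta+\delta<6\eta$. So the homotopy extends over the edges, and then over $X$ by asphericity.
\end{proof}

\subsection{Proof of Theorem 1}

\begin{proof}
Rescale so that $\varepsilon=1$. Croke's estimate [Cr, Prop. 14] states that
\[
v(B(x,r))\geq c_nr^n\qquad\text{for }r\leq i(M)/2.
\]
Give $K$ the distance function of $M$, and let $P$ be a $\rho$-net of $K$, $\rho\leq1$. The balls $B(p,\rho/2)$ are disjoint and lie in $B(K,1)$. Hence $N\leq A\rho^{-n}$ with $A=C_nV$.

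Take $\eta=1/(2n+2)$, and choose $\rho$ as in (\ref{scale}). Apply Proposition 1 to a sufficiently fine triangulation of $K$. Let $Y$ be the $n$-skeleton of $\mathcal N$. It has at most $C_nVL(V)^n$ simplices, and it contains $\varphi(K)$.

Adjacent vertices of $Y$ are points of $K$ at distance less than $2\eta$. Lemma 3 gives a map $\psi:Y\to B(K,1)$. By Proposition 1(i) and (iv),
\[
d(x,\psi\varphi(x))\leq\eta+2n\eta<1,\qquad\forall x\in K.
\]
The minimal geodesics from $x$ to $\psi\varphi(x)$ give a homotopy within $B(K,1)$ from the inclusion of $K$ to $\psi\varphi$.

A shortest geodesic from a point to $K$ is normal to $K$. Since $i(K,M)\geq1$, each $y\in B(K,1)$ has a unique closest point $\Pi(y)\in K$, and $\Pi$ is continuous by the compactness of $K$. Consequently $\Pi\psi\varphi$ is homotopic to the identity of $K$.

If $K=M$, take the triangulation from Lemma 2. Then $\varphi_*$ is one-to-one because it has a left inverse. It is onto by Lemma 4(i), since $\pi_1(Y)=\pi_1(\mathcal N)$.
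\end{proof}

\section{Systolic Volume and Entropy}

A bound on the systole gives no bound on the volumes of balls. In place of Croke's estimate we use the following two regularization theorems.

(R1) (Gromov [Gr2, 6.4.A]; see [Bu] for a detailed proof.) Let $G$ and $a$ be as in Theorem 2(i). For every $e>0$, there is a geometric cycle $X$ for $a$ such that $\mathrm{sys}(X)=1$, $v(X)\leq\sigma(a)+e$, and
\[
v(B(x,r))\geq c_nr^n,\qquad\forall x\in X,\quad e\leq r\leq1/2.
\]

(R2) (Rudyak and Sabourau [RS], in the form used in [BBB].) Let $G$ be as in Theorem 2(ii). For every $e>0$, there is a $2$-dimensional Riemannian polyhedron $X$ with $\pi_1(X)\cong G$ which has the same three properties, with $n=2$ and with $\sigma(G)$ in place of $\sigma(a)$.

In particular, $\sigma(a)$ and $\sigma(G)$ are positive.

\subsection{Proof of Theorem 2}

\begin{proof}
i. Write $\sigma=\sigma(a)$. Let $A=2^{n+1}\sigma/c_n$, with the constant of (R1). Take $\eta=1/7$, and choose $\rho$ as in (\ref{scale}). Then choose $f:X\to BG$ by (R1), with $e=\min\{\sigma,\rho/2\}$. Since $v(X)\leq2\sigma$, a $\rho$-net of $X$ has $N\leq A\rho^{-n}$ points.

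Apply Proposition 1 to a subdivision given by Lemma 2. The $n$-skeleton $Y$ of $\mathcal N$ has at most $C_n\sigma L(\sigma)^n$ simplices. Since $6\eta<\mathrm{sys}(X)$, Lemma 4(ii) gives $F$ with $F\circ\varphi\simeq f$.

Let $z$ be the image under $\varphi$ of the simplicial fundamental cycle of $X$. Then $F_*[z]=a$. A simplex which is not rainbow is mapped to zero. So the sum of the absolute values of the coefficients of $z$ is at most
\[
4\cdot C_nv(X)\delta^{-n}\cdot(2\delta/\rho)^n\leq C_n\sigma L(\sigma)^n.
\]

ii. Repeat the construction with (R2) and a map $f:X\to BG$ which induces an isomorphism of fundamental groups. By Lemma 4, $\varphi_*$ is onto and $F_*\varphi_*$ is an isomorphism. Hence the $2$-skeleton of $\mathcal N$ has fundamental group $G$. It has at most $4\cdot41^3N\leq C\sigma(G)L(\sigma(G))^2$ triangles.
\end{proof}

\begin{proof}[Proof of Corollary 1]
Let $Y$ be a complex with $f_k$ simplices of dimension $k$. Then $b_k(Y;\mathbf F)\leq f_k$. The torsion of $H_k(Y;\mathbf Z)$ is the torsion of the cokernel of $\partial_{k+1}$. Its order divides every nonzero minor of maximal size of $\partial_{k+1}$. Each column of this matrix has $k+2$ nonzero entries, all $\pm1$. By Hadamard's inequality, the order is at most $(k+2)^{f_{k+1}/2}$.

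Thus it suffices to show that $H_*(M)$ is a direct summand of $H_*(Y)$, with integer and with field coefficients, for a complex $Y$ with at most $C_nVL(V)^n$ simplices. In the first case this follows from Theorem 1. In the second case, take $BG=M$ and $a=[M]$, so that $\sigma(a)\leq V$, and let $Y,F,z$ be given by Theorem 2(i). For every cohomology class $\alpha$ of $M$,
\[
F_*(F^*\alpha\cap[z])=\alpha\cap[M].
\]
By Poincar\'e duality, $F_*$ has a right inverse.
\end{proof}

\subsection{Proof of Theorem 3}

Let $M$ be closed and oriented, let $\Gamma=\pi_1(M)$, and let $S_*$ be the integral singular chain complex of $\widetilde M$. We use the following theorem of Schmidt [Sc]; see also [Lo].

(S) Let $\Gamma$ act on a standard probability space $\Omega$, preserving the measure and essentially freely. Suppose that a cycle $\sum_jf_j\otimes s_j$ in $L^\infty(\Omega,\mathbf Z)\otimes_\Gamma S_n$, where the $s_j$ are singular simplices, is homologous to the image of an integral fundamental cycle of $M$. Then
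\[
\sum_kb_k^{(2)}(M)\leq C_n\sum_j\int_\Omega|f_j|.
\]

\begin{proof}
The first inequality of Theorem 3 follows from $\chi=\sum(-1)^kb_k^{(2)}$. A double cover doubles the $L^2$-Betti numbers and at most doubles $\omega^n$. So we may assume that $M$ is oriented. Fix a metric $g$ and a number $\beta>\mathrm{ent}(g)$, and set $\rho=1/\beta$.

\textbf{Step 1. The labels.} Let $P\subset\widetilde M$ be an orbit of $\Gamma$. Let $\Omega=[0,\infty)^P$ be the space of random weights of mean $\rho$. The group $\Gamma$ is infinite, and it acts on $\Omega$ by shifts, preserving the measure and essentially freely.

By the choice of $\beta$, $\sum_pe^{-\beta d(x,p)}<\infty$ for each $x$. By the Borel--Cantelli lemma, almost surely only finitely many $u_p(x)$ exceed any given number. So $\ell(x)$ is almost surely well defined, and it agrees with the label computed from any sufficiently large finite subset of $P$. Therefore (\ref{rain}) remains valid.

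Triangulate $M$ by Lemma 2, and let $\widetilde\tau$ be the lifted triangulation. Choose one lift of each $n$-simplex. By (\ref{rain}), the sum over these lifts satisfies
\begin{equation}\label{dens}
\sum_s\mathbf P(s\text{ is rainbow})\leq C_n\beta^nv(M).
\end{equation}

Now replace each $t_p$ by its remainder modulo a large number $b$, and call the new labels $\ell_b$. They are again almost surely well defined. No weight has increased, so $\ell_b(x)=\ell(x)$ whenever $t_{\ell(x)}<b$. Hence for large $b$, (\ref{dens}) holds for $\ell_b$ with twice the constant. Fix such a $b$. We have $d(x,\ell_b(x))\leq b+\mathrm{diam}(M)$, so that $\ell_b(x)$ takes only finitely many values on $\Omega$ for each $x$. The labels are equivariant: $\ell_b(\gamma x;\gamma t)=\gamma\ell_b(x;t)$.

\textbf{Step 2. The cycle.} Let $E$ be the simplicial complex of all nonempty finite subsets of $P$. It is contractible. Since $M$ is aspherical, $\Gamma$ is torsion free, and so it acts freely on $E$. Since $\widetilde M$ is contractible, there is an equivariant map $E\to\widetilde M$. Composing barycentric subdivision with this map gives an equivariant chain map $\theta$ from the oriented simplicial chains of $E$ to $S_*$. It takes vertices to points, and it takes each $n$-simplex to a signed sum of $(n+1)!$ singular simplices.

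For almost every $t\in\Omega$, the labels $\ell_b$ define a simplicial map $\varphi_t:\widetilde\tau\to E$. For an oriented simplex $s$ of $\widetilde\tau$, the function $t\mapsto\theta(\varphi_t)_\#s$ is measurable and takes finitely many values. So it is an element $\Lambda(s)$ of $L^\infty(\Omega,\mathbf Z)\otimes S_*$. This defines a chain map
\[
\Lambda:C_*(\widetilde\tau)\to L^\infty(\Omega,\mathbf Z)\otimes S_*,
\]
equivariant for the diagonal action. An ordering of the vertices in $M$ gives a second equivariant chain map, $s\mapsto1\otimes s$.

The domain is a complex of free $\mathbf Z\Gamma$-modules. The range is a resolution of $L^\infty(\Omega,\mathbf Z)$, because $\widetilde M$ is contractible. Both maps induce the inclusion $\mathbf Z\subset L^\infty(\Omega,\mathbf Z)$ on $H_0$. Hence they are equivariantly chain homotopic.

Pass to the quotients by $\Gamma$. The image under $\Lambda$ of the simplicial fundamental cycle of $M$ satisfies the hypothesis of (S). Since $(\varphi_t)_\#s=0$ unless $s$ is rainbow, (\ref{dens}) gives
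\[
\sum_kb_k^{(2)}(M)\leq C_n(n+1)!\sum_s\mathbf P(s\text{ is rainbow})\leq C_n\beta^nv(M).
\]
Let $\beta$ decrease to $\mathrm{ent}(g)$, and take the infimum over $g$.
\end{proof}

\section{Optimality and Estimates on the Number of Types}

\subsection{Optimality}

For every $n\geq2$, there are closed orientable hyperbolic $n$-manifolds $M_j$ with volumes $v_j\to\infty$ and $i(M_j)\geq c\log v_j$, where $c>0$ is independent of $j$. These are congruence covers of an arithmetic manifold, see [BuS] and [Mu]. The numbers $V_j=v_j/i(M_j)^n$ satisfy
\[
\sigma([M_j])\leq V_j\qquad\text{and}\qquad V_jL(V_j)^n=O(v_j).
\]
On the other hand, $h([M_j])\geq\|M_j\|\geq c_nv_j$ by [Gr1]. For even $n$, the sum of the Betti numbers is at least $|\chi(M_j)|=c_nv_j$.

For $n=2$, we also have $3\kappa(\pi_1M_j)\geq b_1(M_j)$. Indeed, a complex with $\kappa$ triangles gives a presentation in which at most $3\kappa$ generators occur in the relators, and a surface group has no free factor $\mathbf Z$.

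Hence $\log^n$ cannot be replaced by a function of smaller order in Theorem 2, nor in Theorem 1 and Corollary 1 for even $n$. For odd $n$, take the products of the $(n-1)$-dimensional examples with circles of length $2i(M_j)$. They show that the exponent in Corollary 1 is at least $n-1$.

\subsection{The number of types}

Let $\mathcal M(n,V)$ be the class of closed connected Riemannian $n$-manifolds with $v(M)\leq V\,i(M)^n$. There are at most $\exp(C_nS\log S)$ simplicial complexes of dimension at most $n$ with at most $S\geq2$ simplices. By Theorem 1, the number of fundamental groups in $\mathcal M(n,V)$ is at most $\exp(C_nVL(V)^{n+1})$.

For homotopy types we use another sparse record, the greedy spanner of [ADDJS]. The power of the logarithm is not claimed to be optimal here.

\begin{proposition}
$\mathcal M(n,V)$ has at most $\exp(C_nVL(V)^{2n+1})$ homotopy types.
\end{proposition}

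\begin{proof}
Rescale so that $i(M)=1$, and let $\rho=c/L(V)^2$ with $c=c(n)$ small. By Croke's estimate, a $\rho$-net $P$ has at most $N=C_nV\rho^{-n}$ points. Let $D=2\log_2N+2$. Then $D^2\rho$ is as small as we wish when $c$ is small, uniformly in $V$.

Join two points of $P$ when their distance is at most $3\rho$. Let $H$ be a maximal subgraph on the vertex set $P$ which has no cycle of length at most $D$. Then $H$ has fewer than $2N$ edges. Otherwise it would have a subgraph with all degrees at least $3$, and hence a cycle of length at most $D$. So there are at most $\exp(C_nVL(V)^{2n+1})$ possibilities for $H$.

Suppose that $M$ and $M'$ give isomorphic graphs, and write the isomorphism as $p\mapsto p'$. By maximality, two points of $P$ at distance at most $3\rho$ are joined by at most $D$ edges of $H$. Hence $d(p,q)\leq3\rho$ implies $d(p',q')\leq3D\rho$. By dividing a minimal geodesic into arcs of length at most $\rho$,
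\[
d(p',q')\leq3D\,(d(p,q)+\rho),\qquad\forall p,q\in P.
\]
The same holds with $M$ and $M'$ exchanged.

Triangulate $M$ with simplices of diameter at most $\rho$. Send each vertex to $p'$, where $p\in P$ is within $\rho$ of it, and extend by Lemma 3 to $f:M\to M'$. For every $x$ there is $p\in P$ with $d(x,p)\leq2\rho$ and $d(f(x),p')\leq3nD\rho$. Define $f':M'\to M$ in the same way. These inequalities show that $f'f$ and $ff'$ move each point by at most $C_nD^2\rho<1$. So both are homotopic to the identity along minimal geodesics.
\end{proof}

In dimension three the cells of the labels give more. We use three facts about Matveev's complexity $c(M)$ of a closed orientable $3$-manifold [Ma, Chapters 1 and 2].

a. If $\Sigma\subset M$ is a simple polyhedron whose complement is a disjoint union of open balls, then $c(M)$ is at most the number of true vertices of $\Sigma$.

b. $c$ is additive under connected sums.

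c. An irreducible $M$ other than $S^3$, $\mathbf{RP}^3$ and the lens space $L_{3,1}$ can be obtained by gluing $c(M)$ tetrahedra along their faces.

\begin{proposition}
Every orientable $M\in\mathcal M(3,V)$ has a triangulation with at most $CV\log^3(2+V)$ tetrahedra. Hence these manifolds have at most $\exp(CVL(V)^4)$ diffeomorphism types.
\end{proposition}

\begin{proof}
Rescale so that $i(M)=1$. Choose $\rho$ and $P$ as in the proof of Theorem 1, and take random weights of mean $\rho$. Let $\mathcal G$ be the event that all $t_p\leq\rho\log(4N)$, which has probability at least $3/4$. On $\mathcal G$, $u_p(x)=\Phi(x)$ implies $d(x,p)<1$.

Let $\Sigma$ be the set where the maximum $\Phi$ is attained by at least two points of $P$. Almost surely $\Sigma\cap P=\emptyset$. The function $d(\cdot,p)$ is smooth on $B(p,1)-\{p\}$. By Sard's theorem, almost surely $(t_{p_j}-t_{p_0})_{j=1}^k$ is a regular value of
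\[
\big(d(\cdot,p_j)-d(\cdot,p_0)\big)_{j=1}^k
\]
on the intersection of these punctured balls, for all distinct $p_0,\dots,p_k\in P$. So on $\mathcal G$, almost surely at most four functions attain the maximum at any point, and their differences have independent gradients. Thus $\Sigma$ is a simple polyhedron, and its true vertices are the points where four functions attain the maximum.

The complement of $\Sigma$ is the disjoint union of the open sets $\{u_p>u_q,\ \forall q\neq p\}$. As in Proposition 1(v), each nonempty one is star shaped about $p$ within $B(p,1)$. Hence it is an open ball.

Let $Z$ be the number of true vertices on $\mathcal G$, and let $Z=0$ otherwise. By (\ref{lip}), $m(y,\delta)\geq4$ on the ball of radius $\delta/2$ about each true vertex. For small $\delta$ these balls are disjoint, and their volumes are asymptotic to $\pi\delta^3/6$. By Fatou's lemma and Lemma 1,
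\[
\mathbf EZ\leq\liminf_{\delta\to0}\frac6{\pi\delta^3}\int_M\mathbf P\big(m(y,\delta)\geq4\big)\,dy\leq\frac{6V}{\pi\rho^3}.
\]
So there are weights in $\mathcal G$ for which $\Sigma$ is as above and $Z\leq12V/(\pi\rho^3)$. By (a), $c(M)\leq CVL(V)^3$.

By (c) and two barycentric subdivisions, each prime summand $M'$ of $M$ has a triangulation with at most $C(c(M')+1)$ tetrahedra. By Grushko's theorem and the Poincar\'e conjecture, the number of nontrivial summands is at most the rank of $\pi_1(M)$. This is at most $CVL(V)^3$ by Theorem 1. Form the connected sum of the triangulations and use (b). The last assertion holds because a triangulation of a $3$-manifold determines its diffeomorphism type.
\end{proof}

The bound on the number of tetrahedra is optimal. A triangulation of the manifold $M_j$ of Section 5.1 has at least $\|M_j\|\geq c_3v_j$ tetrahedra.

\section{References}

[A] H. Alpert, \textit{Growth in the universal cover under large simplicial volume}, arXiv preprint, 2024.

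[ADDJS] I. Alth\"ofer, G. Das, D. Dobkin, D. Joseph and J. Soares, \textit{On sparse spanners of weighted graphs}, Discrete Comput. Geom., \textbf{9} (1993), 81--100.

[BB] I. Babenko and F. Balacheff, \textit{Systolic volume of homology classes}, Algebr. Geom. Topol., \textbf{15} (2015), 733--767.

[BBB] I. Babenko, F. Balacheff and G. Bulteau, \textit{Systolic geometry and simplicial complexity for groups}, J. Reine Angew. Math., \textbf{757} (2019), 247--277.

[BrS] S. Braun and R. Sauer, \textit{Volume and macroscopic scalar curvature}, Geom. Funct. Anal., \textbf{31} (2021), 1321--1376.

[Bu] G. Bulteau, \textit{Cycles g\'eom\'etriques r\'eguliers}, Bull. Soc. Math. France, \textbf{143} (2015), 727--761.

[BuS] P. Buser and P. Sarnak, \textit{On the period matrix of a Riemann surface of large genus}, Invent. Math., \textbf{117} (1994), 27--56.

[Ch] L. Chen, \textit{Covering trick and embolic volume}, arXiv preprint.

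[Cr] C. Croke, \textit{Some isoperimetric inequalities and eigenvalue estimates}, Ann. Sci. \'Ecole Norm. Sup., \textbf{13} (1980), 419--435.

[D1] O. C. Durumeric, \textit{Finiteness theorems, average volume and curvature}, Amer. J. Math., \textbf{111} (1989), 973--990.

[D2] O. C. Durumeric, \textit{Thickness formula and $C^1$-compactness for $C^{1,1}$ Riemannian submanifolds}, arXiv preprint, April 2002.

[FMW] M. Fr\k{a}czyk, S. Mellick and A. Wilkens, \textit{Poisson--Voronoi tessellations and fixed price in higher rank}, arXiv preprint, 2023.

[Gr1] M. Gromov, \textit{Volume and bounded cohomology}, Publ. Math. IH\'ES, \textbf{56} (1982), 5--99.

[Gr2] M. Gromov, \textit{Filling Riemannian manifolds}, J. Differential Geom., \textbf{18} (1983), 1--147.

[Gr3] M. Gromov, \textit{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Notes 182, Cambridge Univ. Press, 1993.

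[Gu] L. Guth, \textit{Volumes of balls in large Riemannian manifolds}, Annals of Math., \textbf{173} (2011), 51--76.

[Lo] C. L\"oh, \textit{Ergodic theoretic methods in group homology}, SpringerBriefs in Mathematics, Springer, 2020.

[Ma] S. Matveev, \textit{Algorithmic topology and classification of $3$-manifolds}, 2nd edition, Springer, 2007.

[MPVX] G. L. Miller, R. Peng, A. Vladu and S. C. Xu, \textit{Improved parallel algorithms for spanners and hopsets}, Proc. SPAA 2015, 192--201.

[MPX] G. L. Miller, R. Peng and S. C. Xu, \textit{Parallel graph decompositions using random shifts}, Proc. SPAA 2013, 196--203.

[Mu] P. G. P. Murillo, \textit{Systole of congruence coverings of arithmetic hyperbolic manifolds}, Groups Geom. Dyn., \textbf{13} (2019), 1083--1102.

[RS] Y. Rudyak and S. Sabourau, \textit{Systolic invariants of groups and $2$-complexes via Grushko decomposition}, Ann. Inst. Fourier, \textbf{58} (2008), 777--800.

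[Sa] R. Sauer, \textit{Amenable covers, volume and $L^2$-Betti numbers of aspherical manifolds}, J. Reine Angew. Math., \textbf{636} (2009), 47--92.

[Sc] M. Schmidt, \textit{$L^2$-Betti numbers of $\mathcal R$-spaces and the integral foliated simplicial volume}, thesis, Universit\"at M\"unster, 2005.

[Y] T. Yamaguchi, \textit{Homotopy type finiteness theorems for certain precompact families of Riemannian manifolds}, Proc. Amer. Math. Soc., \textbf{102} (1988), 660--666.

\end{document}
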